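\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\N{\mathbb{N}}
\newcommand\Pro{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\g{\mathfrak{g}}
\newcommand\h{\mathfrak{h}}
\newcommand\fu{\mathfrak{u}}
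\newcommand\fj{\mathfrak{j}}
\newcommand\fr{\mathfrak{r}}
\newcommand\bG{\mathbf{G}}
\newcommand\bL{\mathbf{L}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\cF{\mathcal{F}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title[Steered random walks \& orbit closures]{Steered Markov random walks and Shah's conjecture on arithmetic homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a group whose Zariski closure is generated by unipotent one-parameter subgroups. We prove that every orbit closure of $\Lambda$ on an arithmetic quotient $G/\Gamma$ is homogeneous. This is the arithmetic case of a conjecture of Shah, and it unifies theorems of Ratner--Shah and Benoist--Quint.
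We first construct a Markov random walk on $\Lambda$ that is steered so that all of its trajectories follow the powers of one element, up to unipotent factors and a bounded error.
We then prove recurrence and drift statements for this walk, which produce unipotent orbits inside the orbit closure.
Ratner's theorems and an induction finish the proof.
\end{abstract}
\maketitle

\section{Introduction}
Let $\bG$ be a linear algebraic group over $\Q$, $G=\bG(\R)$, and $\Gamma$ an arithmetic subgroup. The basic example is $G=\SL_d(\R)$, $\Gamma=\SL_d(\Z)$.
A closed subset $Y$ of $X=G/\Gamma$ is \emph{homogeneous} if it is an orbit of a closed subgroup $F$ and carries an $F$-invariant probability measure.
One of the main motives for studying random walks on $X$ is a question in which no randomness appears: for which subgroups $\Lambda$ of $G$ are all orbit closures $\overline{\Lambda x}$ homogeneous?

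\subsection{Orbit Closures}
Two large classes of such groups are known. The first comes from Ratner's theorem, which Shah extended to discrete groups and disconnected ambient groups.

\begin{theorem}[Ratner~\cite{Ra}, Shah~\cite{Sh98}]\label{thm:RS}
Let $E$ be a Lie group, not necessarily connected, $\Gamma$ a lattice in $E$, and $\Lambda\subset E$ a subgroup generated by $\Ad$-unipotent elements. Then every $\Lambda$-orbit closure in $E/\Gamma$ is a homogeneous orbit of a group containing $\Lambda$.
\end{theorem}

The groups in the second class need not contain any unipotent element.

\begin{theorem}[Benoist--Quint~\cite{BQ1,BQ3}]\label{thm:BQ}
The same conclusion holds if $\Lambda$ is closed and compactly generated, and the Zariski closure of $\Ad(\Lambda)$ is Zariski connected and semisimple without compact factors.
\end{theorem}

Shah~\cite{Sh98} conjectured that the conclusion holds whenever the Zariski closure of $\Lambda$ is generated by unipotent one-parameter subgroups; see the introduction of~\cite{BH} for a recent account.
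The random walk method has since been developed by Eskin--Lindenstrauss~\cite{EL}, Simmons--Weiss~\cite{SW}, Prohaska--Sert~\cite{PS}, B\'enard--de Saxc\'e~\cite{BS} and Prohaska--Sert--Shi~\cite{PSS}, among others.
These works assume semisimplicity or some form of uniform expansion. For instance, \cite[Theorem~1.7]{EL} requires an invariant splitting of $\g$ into an expanded part and a part on which the action is bounded.
No such splitting exists for $\SL_2(\R)\ltimes\R^2\subset\SL_3(\R)\subset\SL_4(\R)$.
Our main result needs no assumption of this kind.

\begin{theorem}\label{thm:main}
Let $H\subset G$ be a subgroup generated by unipotent one-parameter subgroups, and let $\Lambda$ be any Zariski dense subgroup of $H$. Then $\overline{\Lambda x}$ is homogeneous for every $x\in X$.
\end{theorem}

The group $\Lambda$ is not assumed to be discrete or finitely generated.
We will derive Theorem~\ref{thm:main} from a description of the closure, which uses the following terms.
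A connected $\Q$-group $\bG$ is \emph{standard} if it is a semidirect product of a simply connected semisimple group and a unipotent group.
Then $G$ is connected and $\Gamma$ is a lattice. Every connected normal $\Q$-subgroup $\bL$ is standard, and so is $\bG/\bL$. We write $X/L$ for the arithmetic quotient $G/L\Gamma$.
A point $g\Gamma$ is \emph{generic} if $g^{-1}Hg$ lies in no proper $\Q$-subgroup of $\bG$.
A point is \emph{tame} if its $\Lambda$-orbit lies in finitely many orbits of the largest compact connected normal subgroup of $G$. It is \emph{tame modulo $L$} if its image in $X/L$ is tame.

\begin{theorem}\label{thm:structure}
Let $H$ and $\Lambda$ be as above, $\bG$ standard and $x\in X$ generic. Then there is a connected normal $\Q$-subgroup $\bL$ of $\bG$ such that $\overline{\Lambda x}$ is $L$-invariant and $x$ is tame modulo $L$.
\end{theorem}

We do not treat non-arithmetic lattices, which Shah's conjecture also covers. Nor do we claim equidistribution for a prescribed random walk on $\Lambda$.

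\subsection{Markov Random Walks}
Prohaska--Sert~\cite{PS} extended the theory to Markovian increments, taking the dependence as given. Here we use the dependence as a tool, since for orbit closures the walk may be chosen freely.

After a bounded change of coordinates, a product of suitable random elements of $\Lambda$ has the form $ju$. Here $u$ is unipotent and $j$ centralizes a split torus.
For i.i.d.\ increments, $j$ fluctuates without bound. When $H$ has a unipotent radical, these fluctuations take place in a non-commutative group, which obstructs the usual proofs of both drift and recurrence.
We remove them by feedback. Each step consists of a free random choice followed by a correction, which depends on the error accumulated so far.
In the new coordinates the increments are $au_n$, with $a$ \emph{fixed} and $u_n$ unipotent (Theorem~\ref{thm:steer}).
The corrections exist because, in the asymptotic cone of the centralizer, the attainable values of $j$ have non-empty interior.

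The remaining ingredients adapt known ideas.
Lemma~\ref{lem:density} is a non-reductive version of density theorems of Benoist~\cite{Ben2} and Guivarc'h--Raugi~\cite{GR}. The controlled invariant set of Theorem~\ref{thm:steer} is similar in spirit to the recurrent compact sets of Moreira--Yoccoz~\cite{MY}.
Avoidance of singular sets follows the linearization of Dani--Margulis~\cite{DM}, implemented through the non-divergence estimate of Kleinbock--Margulis~\cite{KM,Kl}.
The drift combines the resampling of the past from~\cite{BQ1} with Ratner's polynomial divergence, used in the manner of Lindenstrauss~\cite{Lin}.
Lee--Oh~\cite{LO} earlier approached Theorem~\ref{thm:BQ} for $\mathrm{SO}(d,1)$ through polynomial divergence.

\subsection{Applications}
Theorem~\ref{thm:structure} gives a simple criterion for density.

\begin{corollary}\label{cor:dense}
Let $H\subsetneq\SL_d(\R)$ be generated by unipotent one-parameter subgroups and contained in no proper $\Q$-subgroup of $\SL_d$. Then $\Lambda\SL_d(\Z)$ is dense in $\SL_d(\R)$ for every Zariski dense subgroup $\Lambda$ of $H$.
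\end{corollary}

On tori, we obtain a complement to the theorems of Guivarc'h--Starkov~\cite{GS} and Muchnik~\cite{Mu} that assumes neither irreducibility nor semisimplicity.

\begin{corollary}\label{cor:torus}
Let $\Lambda\subset\SL_d(\Z)\ltimes\R^d$ be Zariski dense in a group generated by unipotent one-parameter subgroups. Then every $\Lambda$-orbit closure in $\R^d/\Z^d$ is a finite union of translates of a subtorus.
\end{corollary}

\subsection*{Terminology, Notation, Conventions}
From now until \S\ref{subsec:end}, the group $\bG\subset\SL_d$ is standard, $\Gamma\subset\SL_d(\Z)$, and $x=e\Gamma$ is generic. We put $Y=\overline{\Lambda x}$.
Representations are algebraic and carry Euclidean norms, and $V^H$ denotes the space of $H$-fixed vectors.
We use the basic theory of arithmetic groups~\cite{Bor} freely. In particular, surjective $\Q$-morphisms map arithmetic groups to arithmetic groups, and the inclusion of a $\Q$-subgroup without characters induces a proper map of arithmetic quotients.

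Let $H_1$ be the last term of the derived series of $H$, and put $\Lambda_1=\Lambda\cap H_1$. We write $Z$ and $Z_1$ for the centralizers of $H$ and $H_1$ in $G$.
The group $H_1$ is perfect and generated by unipotents, and $H/H_1$ is unipotent.
The group $\Lambda_1$ contains an iterated commutator subgroup of $\Lambda$, so it is Zariski dense in $H_1$.
Since Zariski dense subgroups of unipotent groups are cocompact, we may fix a relatively compact open set $\Omega_1\ni e$ in $H$ with
\[
H=\Omega_1H_1\Lambda .
\]
We also use two standard facts about a Zariski dense subgroup of a group generated by unipotent one-parameter subgroups. It has a finitely generated Zariski dense subgroup, and a vector with bounded orbit under it is fixed.

\section{Steered Random Walks}\label{sec:steer}
This section takes place inside $H_1$, which we assume to be non-trivial.
We introduce a cocycle in \S\ref{subsec:cocycle} and study its values in \S\ref{subsec:values}. The walk is constructed in \S\ref{subsec:walk}.

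\subsection{Preliminaries on the Bruhat Cocycle}\label{subsec:cocycle}
Write $H_1=S\ltimes N$, with $S$ semisimple without compact factors and $N$ unipotent.
The limit cone of a Zariski dense subgroup of $S$ has non-empty interior~\cite{Ben}.
Hence, after conjugating $S$, there is $\zeta\in\Lambda_1$ whose hyperbolic part $\zeta_h$ lies in a maximal connected split torus $A\subset S$, and such that $\log\zeta_h$ is in the kernel of no non-zero weight of $A$ on $\h_1$.
Decompose
\[
\h_1=\fu^-\oplus\fj\oplus\fu
\]
according to the sign of the weights on $\log\zeta_h$, and let $U^-,U$ be the corresponding unipotent groups.
The centralizer $J$ of $A$ in $H_1$ has Lie algebra $\fj$ and contains $\zeta$.
We have $J=R\rtimes M$, where $M$ is compact and $R=A\times Z_N(A)$ is simply connected nilpotent.
We fix a compact neighbourhood $O$ of $e$ in $U$, and put $\norm P=\sup_O\norm{P(u)}$ for polynomial maps $P$ on $U$.

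\begin{lemma}\label{lem:expansion}
\leavevmode
\begin{enumerate}
\item The $\fj$-components of the brackets $[\fu,\fu^-]$ span $\fj$.
\item Let $a\in J$ be such that all eigenvalues of $\Ad a$ on $\fu$ have modulus $>1$. Let $V$ be a representation of $H_1$, and let $\pi_>$ be the spectral projection of $a$ for the eigenvalues of modulus $>1$. Then
\[
\sup_{u\in O}\norm{\pi_>(up)}\asymp\dist(p,V^{H_1})\qquad(p\in V).
\]
Moreover, there is $c>0$ such that for all large $n$ and all $p\in V$,
\begin{equation}\label{eq:expansion}
\sup_{u\in O}\norm{a^nup}\gg\norm p+\mathrm e^{cn}\dist(p,V^{H_1}).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fj'$ be the span in (i). Then $\fu^-\oplus\fj'\oplus\fu$ is an ideal containing the Lie algebra of $S$. The quotient is nilpotent and perfect, hence zero. This proves (i), and shows that $U$ and $U^-$ generate $H_1$.
Every non-trivial irreducible $S$-submodule of $\h_1$ meets $\fu$, so $S$ and $U$ generate $H_1$ as well.

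The two sides of the first formula in (ii) are seminorms, and the left one vanishes on $V^{H_1}$. Suppose that it vanishes at $p$.
If $p$ had a non-zero component in a non-trivial irreducible $S$-submodule, then the span of the $(U\cap S)$-orbit of that component would contain a highest weight vector.
Such a vector is expanded by $a$, because the $A$-component of $a$ lies in the open Weyl chamber. So $p$ is $S$-fixed.
It follows that $up-p=\pi_>(up)=0$ for all $u\in U$, and $p$ is $H_1$-fixed.

For \eqref{eq:expansion}, write $p=p_0+p_1$ with $p_0$ fixed and $\norm{p_1}=\dist(p,V^{H_1})$.
Then $\sup_O\norm{\pi_>a^nup}\gg \mathrm e^{cn}\norm{p_1}$, while $(1-\pi_>)a^nup=p_0+O(n^{\dim V}\norm{p_1})$.
\end{proof}

The big cell $U^-JU$ is Zariski open in $H_1$. For $\lambda$ in it, write $\lambda=v_\lambda\, j(\lambda)\,u_\lambda$.
More generally, if $v\in U^-$ and $\lambda v$ lies in the big cell, write
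\[
\lambda v=(\lambda\cdot v)\,j(\lambda,v)\,u(\lambda,v)\in U^-JU .
\]
Then $\zeta\cdot v=\zeta v\zeta^{-1}$, $j(\zeta,v)=\zeta$ and $u(\zeta,v)=e$, and we have the cocycle identities
\begin{equation}\label{eq:cocycle}
\begin{aligned}
j(\lambda'\lambda,v)&=j(\lambda',\lambda\cdot v)\,j(\lambda,v),\\
u(\lambda'\lambda,v)&=j(\lambda,v)^{-1}\,u(\lambda',\lambda\cdot v)\,j(\lambda,v)\,u(\lambda,v).
\end{aligned}
\end{equation}

Identify $U$ and $U^-$ with their Lie algebras, and let $\cV$ be the closed unit ball of $U^-$.
Call $\lambda\in\Lambda_1$ a \emph{letter} if $\lambda\cV$ lies in the big cell, $v\mapsto\lambda\cdot v$ is a $\frac12$-Lipschitz map from $\cV$ to itself, and $\norm{\Ad j(\lambda,v)^{-1}|_\fu}\le\frac12$ for all $v\in\cV$.
After replacing $\zeta$ by a power, $\zeta$ is a letter. For every $\lambda\in\Lambda_1$ in the big cell, $\zeta^k\lambda\zeta^k$ is a letter once $k$ is large.
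Each element of $\Lambda_1$ is a product of two elements of $\Lambda_1$ in the big cell.
We may therefore fix finitely many letters, including $\zeta$, that generate a Zariski dense semigroup $\Pi$.

We view elements of $\Pi$ as words $w$ of length $\abs w$. By \eqref{eq:cocycle}, the elements $u(w,v)$ with $w\in\Pi$ and $v\in\cV$ are bounded, and
\begin{equation}\label{eq:length}
\abs{\det\Ad j(w,v)|_\fu}\ge2^{\abs w}.
\end{equation}
A product of $n$ elements of a compact subset of $J$ acts on $\fj$ with norm $O(n^{\dim J})$. Since letters contract $\cV$, this gives a constant $C$ with
\begin{equation}\label{eq:forget}
j(w,v)j(w)^{-1}\longrightarrow e\quad\text{as }\abs w^C\norm v\to0 .
\end{equation}

\subsection{The Attainable Values}\label{subsec:values}
We first show that the cocycle cannot be confined to a small compact set in any quotient.

\begin{lemma}\label{lem:density}
Let $J_0$ be an open subgroup of $J$ containing $j(\Pi)$, and let $\pi\colon J_0\to\bar J$ be a continuous surjective homomorphism onto a Lie group. If the closure $\Sigma$ of $\pi(j(\Pi))$ is compact, then it is an open subgroup of $\bar J$.
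\end{lemma}
\begin{proof}
There is a sequence of exponents $k\to\infty$ along which $\pi(\zeta^k)\to e$. Along it, $\pi j(\lambda\zeta^k\lambda')\to\pi j(\lambda)\,\pi j(\lambda')$ for $\lambda,\lambda'\in\Pi$. So $\Sigma$ is a compact semigroup, hence a group.
We have $j(\lambda\lambda')=j(\lambda)\,j(u_\lambda v_{\lambda'})\,j(\lambda')$. Applying this to $\lambda\zeta^k$ and $\zeta^{k'}\lambda'$ gives
\[
\pi j\bigl(\zeta^{-k}u_\lambda\zeta^k\;\zeta^{k'}v_{\lambda'}\zeta^{-k'}\bigr)\in\Sigma\qquad(k,k'\ge0).
\]

We claim that an analytic function $F$ near $e\in U$ is zero if, for each $\lambda\in\Pi$, it vanishes at $\zeta^{-k}u_\lambda\zeta^k$ for all large $k$.
Otherwise, group the Taylor series of $F$ by the eigenvalues of conjugation by $\zeta_h^{-1}$. Let $F_\kappa$ be the non-zero polynomial belonging to the largest eigenvalue $\kappa$ that occurs.
With $\zeta_0=\zeta_h^{-1}\zeta$, we have
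\[
F(\zeta^{-k}u_\lambda\zeta^k)=\kappa^k\bigl(F_\kappa(\zeta_0^{-k}u_\lambda\zeta_0^k)+o(1)\bigr).
\]
Thus $F_\kappa(\zeta_0^{-k}u_\lambda\zeta_0^k)\to0$. This is a linear recurrence sequence whose roots have modulus one, so it vanishes identically.
Hence $F_\kappa(u_\lambda)=0$ for all $\lambda\in\Pi$, which contradicts Zariski density. The same argument applies to $U^-$.

Near $e$, the group $\Sigma$ is the zero set of an analytic map. Applying the claim in each variable, we find $\pi j(uv)\in\Sigma$ for all $(u,v)$ near $(e,e)$.
The mixed second derivative of $j(uv)$ at $(e,e)$ is the $\fj$-component of the bracket. By Lemma~\ref{lem:expansion}(i), the Lie algebra of $\Sigma$ is that of $\bar J$.
\end{proof}

In particular, the $M$-components of $j(\Pi)$ are dense in an open subgroup $M_0$ of $M$. Put $J_0=R\rtimes M_0$. Since $\cV$ is connected, $J_0$ contains all the values $j(w,v)$.

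Identify $R$ with its Lie algebra, and write the latter as $\fr_1\oplus\fr_2\oplus\cdots$ using $M$-invariant complements in the lower central series.
Let $\delta_T$ act on $\fr_i$ by $T^i$, and put $\delta_T(rm)=\delta_T(r)m$ for $r\in R$, $m\in M_0$.
We need two standard facts about these dilations~\cite{Gui,Bre}.
\begin{itemize}
\item As $T\to\infty$, the products $\delta_T^{-1}(\delta_Tb\cdot\delta_Tb')$ converge locally uniformly to a group law $J_\infty=R_\infty\rtimes M_0$, where $R_\infty$ is nilpotent and generated by $\fr_1$.
\item For a compact set $\mathcal K\subset J_0$, the sets $\delta_n^{-1}(\mathcal K^n)$ are uniformly bounded.
\end{itemize}
Fix a non-principal ultrafilter on $\N$, along which all limits in $T$ are taken.
Let $\cC\subset J_\infty$ be the set of all limits of sequences $\delta_T^{-1}j(w_T)$ with $w_T\in\Pi$. This set is closed. By \eqref{eq:length}, the words in such a sequence have length $O(T)$.

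\begin{proposition}\label{prop:cone}
\leavevmode
\begin{enumerate}
\item Given $b\in\cC$ and any $v_T\in\cV$, there are $w_T\in\Pi$ with $\delta_T^{-1}j(w_T,v_T)\to b$.
\item The set $\cC$ is a semigroup containing $M_0$, and $\cC\cap R_\infty$ has non-empty interior in $R_\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $\delta_T^{-1}j(w_T)\to b$. Choose $k_T\asymp\sqrt T$ such that the $M$-component of $\zeta^{k_T}$ tends to $e$. Then $\delta_T^{-1}\zeta^{k_T}\to e$ and $\norm{\zeta^{k_T}\cdot v_T}\le2^{-k_T}$.
By \eqref{eq:cocycle} and \eqref{eq:forget}, the words $w_T\zeta^{k_T}$ satisfy (i).
It follows from (i) and \eqref{eq:cocycle} that $\cC$ is a semigroup. Constant sequences of words show that $M_0\subset\cC$.

Let $\mathfrak w$ be the $M_0$-invariant set of those $\xi\in\fr_1$ for which $\R_{\ge0}\xi\subset\cC$.
A semigroup in a connected Lie group has non-empty interior if it contains one-parameter semigroups whose directions generate the Lie algebra~\cite{Kr}. So it suffices to show that $\mathfrak w$ spans $\fr_1$.
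Suppose that $W=\fr_1/\operatorname{span}\mathfrak w$ is non-zero. Let $\pi\colon J_0\to W\rtimes M_0$ be the natural homomorphism to a group of Euclidean motions.

We claim that there are words of length $O(n)$ for which $\pi j(w)$ has translation part of size $\gg n$.
If the powers of $\pi(\zeta)$ are unbounded, take $w=\zeta^n$.
Otherwise $\pi(\zeta^k)\to e$ along some sequence, and then $\pi j(w\zeta^k,v)\to\pi j(w)$ uniformly in $v$.
So every motion $\pi j(w)$ can be realized with arbitrarily small error by a word that does not depend on the current state $v$.
Choose finitely many such motions whose rotation parts are $\frac1{10}$-dense in $M_0$ for the operator norm on $W$.
By Lemma~\ref{lem:density} the set $\pi j(\Pi)$ is unbounded, so there is a further motion whose translation part is much longer than all of theirs.
Now alternate between this long motion and one of the finitely many others, chosen so as to bring the accumulated rotation back near the identity.
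Appending letters multiplies $\pi j(w)^{-1}$ on the right, so each round advances its translation part by a definite amount in a fixed direction. This proves the claim.

Apply the claim with $n=\lfloor T/i\rfloor$ and multiply the limit by an element of $M_0$. For each $i\in\N$ we obtain $b_i\in\cC\cap R_\infty$ such that the elements $\delta_ib_i$ are bounded and their images in $W$ are bounded away from $0$.
Along a subsequence, the $\fr_1$-component of $\delta_ib_i$ converges to some $\xi$ with non-zero image in $W$.
For $t>0$ we have $b_i^{\lfloor ti\rfloor}=\lfloor ti\rfloor b_i\to t\xi$. Hence $\xi\in\mathfrak w$, a contradiction.
\end{proof}

\subsection{Construction of the Walk}\label{subsec:walk}
Fix $D\ge1$. Let $\cP$ be the space of functions on $U$ given by polynomials of degree at most $D$ in the matrix entries. It is invariant under translations and under conjugation by $J$.

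\begin{theorem}\label{thm:steer}
There exist an element $a\in J$ as in Lemma~\textup{\ref{lem:expansion}(ii)}, a compact set $\Omega\ni e$ in $H_1$, a finite set $F_0\subset\Lambda_1$, an integer $q\ge2$, a number $\eta_0>0$, and, for $h\in\Omega$ and $1\le i\le q$, elements $\mathsf u(h,i)\in U$, $\mathsf h(h,i)\in\Omega$ and sets $U_i(h)\subset U$, with the following properties.
\begin{enumerate}
\item $a\,\mathsf u(h,i)\,h\in\mathsf h(h,i)F_0$.
\item The sets $\{(h,u):u\in U_i(h)\}$ are compact. For all $h\in\Omega$ and $P\in\cP$ there is $i$ such that $\abs P\ge\eta_0\norm P$ on $U_i(h)$.
\item If $h_0\in\Omega$, $u_n=\mathsf u(h_n,i_n)$ and $h_{n+1}=\mathsf h(h_n,i_n)$ for some indices $i_0,i_1,\dots$, then $a^{-n}(au_{n-1})\cdots(au_0)\in U_{i_0}(h_0)$ for all $n\ge1$.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with the free choices. By Zariski density there are $\lambda_1,\dots,\lambda_q\in\Pi$ such that no non-zero $P\in\cP$ vanishes at all the points $u_{\lambda_i}$.
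Choose compact neighbourhoods $U_i$ of these points, so small that each $P\in\cP$ satisfies $\abs P\gg\norm P$ on one of them. Put $\sigma_i=\zeta^k\lambda_i\zeta^k$.
By \eqref{eq:cocycle} and the boundedness of $u(w,v)$, we can fix $k$ so large that
\begin{equation}\label{eq:prefix}
u(w\sigma_i,v)\in\zeta^{-k}U_i\zeta^k\qquad(w\in\Pi,\ v\in\cV).
\end{equation}

Next come the corrections. By Proposition~\ref{prop:cone}(ii) there are $b_\infty\in R_\infty$ and a compact neighbourhood $R_0$ of $e$ in $R_\infty$ with $b_\infty R_0M_0\subset\cC$.
Choose $a_T\in j(\Pi)$ with $\delta_T^{-1}a_T\to b_\infty$, and put $\Omega_T=\delta_T(R_0M_0)$.
We claim that some $T$ has the following property: for all $b\in\Omega_T$, $v\in\cV$ and $i$, there is $w\in\Pi$ with
\begin{equation}\label{eq:control}
a_T\,b\,j(w\sigma_i,v)^{-1}\in\Omega_T .
\end{equation}
If not, choose a failing triple $(b_T,v_T,i_T)$ for every $T$.
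The limit of $\delta_T^{-1}\bigl(a_Tb_T\,j(\sigma_{i_T},v_T)^{-1}\bigr)$ lies in $b_\infty R_0M_0\subset\cC$.
By Proposition~\ref{prop:cone}(i) it equals the limit of $\delta_T^{-1}j(w_T,\sigma_{i_T}\cdot v_T)$ for suitable $w_T$.
Hence $\delta_T^{-1}\bigl(a_Tb_T\,j(w_T\sigma_{i_T},v_T)^{-1}\bigr)\to e$, which contradicts the choice of the triples.

Fix such a $T$. Put $a=a_T$ and $\Omega=\Omega_T\cV^{-1}$.
Given $h=bv^{-1}\in\Omega$ and $i$, choose $\lambda=w\sigma_i$ as in \eqref{eq:control}. By \eqref{eq:length}, only finitely many $\lambda$ occur. Define
\[
\mathsf h(h,i)=a\,b\,j(\lambda,v)^{-1}(\lambda\cdot v)^{-1},\qquad \mathsf u(h,i)=b\,u(\lambda,v)\,b^{-1}.
\]
Then $\mathsf h(h,i)\lambda h^{-1}=a\,\mathsf u(h,i)$, which is (i).
Along a trajectory starting at $h_0=bv^{-1}$, the product in (iii) equals $b\,u(\lambda',v)\,b^{-1}$, where $\lambda'\in\Pi\sigma_{i_0}$ is the product of the words used.
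So (iii) follows from \eqref{eq:prefix} if we set $U_i(h)=b\zeta^{-k}U_i\zeta^kb^{-1}$.
Property (ii) holds because $\cP$ is invariant under conjugation and $b$ ranges over a compact set.
\end{proof}

Let $B=\{1,\dots,q\}^{\N}$, with the uniform Bernoulli measure $\beta$. For $s=(i_n)_n\in B$, let $h_n,u_n$ be as in (iii) and put
\[
g_n=(au_{n-1})\cdots(au_0),\qquad u^{h_0}(s)=\lim_{n\to\infty}a^{-n}g_n\in U_{i_0}(h_0).
\]
The limit exists because conjugation by $a^{-1}$ contracts $U$. If $s'$ denotes $s$ shifted $n$ times, then
\begin{equation}\label{eq:tail}
a^nu^{h_0}(s)=u^{h_n}(s')\,g_n .
\end{equation}
From now on $h_0=e$ and $u(s)=u^e(s)$. Then $h_n^{-1}g_n\in\Lambda_1$.
If $H_1$ is trivial, we put $g_n=h_n=e$, and the statements of \S\ref{subsec:lattices} below hold trivially.

\section{Recurrence and Drift}\label{sec:drift}
We first follow the walk on spaces of lattices (\S\ref{subsec:lattices}) and deduce that it avoids a certain singular subset of $X$ (\S\ref{subsec:singular}). In \S\ref{subsec:drift} we use it to find unipotent orbits in $Y$.

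The walk has to be adapted to the representations in which we use it.
For each connected normal $\Q$-subgroup $\bL$, fix a $\Q$-representation $\rho_L$ of $\bG/\bL$ with finite kernel and with dimension bounded independently of $\bL$.
For example, take the sum of the adjoint representation and the usual representation on a truncated enveloping algebra of the unipotent radical.
Let $d_0$ exceed $d^2$, $2^{\dim G}$ and all the numbers $(\dim\rho_L)^2$. We apply Theorem~\ref{thm:steer} with $D=2^{d_0}d$.
Then $\cP$ contains the restrictions to $U$ of all matrix coefficients of representations of $H_1$ of dimension at most $2^{d_0}$.

\subsection{The Walk on Spaces of Lattices}\label{subsec:lattices}
A function $f$ on $B$ is \emph{$(C,\alpha)$-good} if for every cylinder $B'$ and every $\epsilon>0$,
\[
\beta\{s\in B':\abs{f(s)}<\epsilon\sup\nolimits_{B'}\abs f\}\le C\epsilon^\alpha\beta(B').
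\]

\begin{lemma}\label{lem:good}
There are $C,\alpha>0$ such that $P\circ u$ is $(C,\alpha)$-good for every $P\in\cP$. Moreover, $\sup_B\abs{P\circ u}\gg\norm P$.
\end{lemma}
\begin{proof}
For a cylinder $B'$ of depth $n$, let $P_{B'}(u)=P(a^{-n}ug_n)$. This is an element of $\cP$.
By \eqref{eq:tail}, we have $P(u(s))=P_{B'}(u^{h_n}(s'))$ on $B'$. Hence $\abs{P\circ u}\ll\norm{P_{B'}}$ on $B'$.
By Theorem~\ref{thm:steer}(ii), we have $\abs{P\circ u}\ge\eta_0\norm{P_{B'}}$ on at least one of the $q$ subcylinders of depth $n+1$.
By compactness, there is $\kappa\in(0,1)$ such that $\norm{P_{B''}}\ge\kappa\norm{P_{B'}}$ for each of these subcylinders $B''$.
Iterating, the subset of $B'$ on which $\abs{P\circ u}<\eta_0\kappa^i\norm{P_{B'}}$ has relative measure at most $(1-1/q)^i$.
\end{proof}

The ultrametric space $B$ is Besicovitch and $\beta$ is doubling. So the following is a special case of \cite[Theorem~2.2]{Kl}.

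\begin{theorem}[Kleinbock--Margulis, Kleinbock]\label{thm:KM}
Let $\Delta$ be a lattice in a Euclidean space $W$, let $\psi\colon B\to\GL(W)$ be continuous, and let $0<\epsilon\le\rho\le1$.
Suppose that for every primitive sublattice $\Delta'\neq0$ of $\Delta$, the function $\cov(\psi(s)\Delta')$ is $(C,\alpha)$-good with supremum at least $\rho^{\rk\Delta'}$.
Then $\psi(s)\Delta$ has a non-zero vector shorter than $\epsilon$ with probability $O((\epsilon/\rho)^\alpha)$. The implied constant depends only on $C,\alpha,q$ and $\dim W$.
\end{theorem}

For a lattice $\Delta$ in a representation $V$, let $m(\Delta)$ be the least norm of a non-zero $H_1$-fixed vector in $\bigwedge\Delta$.
The function $m$ is $H_1$-invariant and bounded below on compact sets of lattices.

\begin{proposition}\label{prop:avoid}
Let $V$ be a representation of $H_1$ with $\dim V\le d_0$, and let $\rho,r,\eta>0$. There is $\epsilon>0$ with the following property. If $m(\Delta)\ge\rho$ and $n$ is large in terms of $\Delta$, then with probability at least $1-\eta$,
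\begin{enumerate}
\item $g_n\Delta$ has no non-zero vector shorter than $\epsilon$, and
\item every $p\in g_n\Delta$ with $\norm p\le r$ and $\dist(p,V^{H_1})\le\epsilon$ lies in $V^{H_1}$.
\end{enumerate}
Moreover, $\norm{g_np}\to\infty$ in probability for every $p\in V\setminus V^{H_1}$.
\end{proposition}
\begin{proof}
By \eqref{eq:tail} we may replace $g_n$ by $a^nu(s)$. The last assertion then follows from \eqref{eq:expansion} and Lemma~\ref{lem:good}.
Since $\bigwedge\Delta$ is discrete, the same two facts show that $\sup_s\norm{a^nu(s)w}\to\infty$ uniformly over the non-fixed $w\in\bigwedge\Delta$.
So for large $n$, only invariant sublattices matter in the hypothesis of Theorem~\ref{thm:KM}. Taking $\psi(s)=a^nu(s)$ gives (i).

For (ii), put $c=1/(2\dim V)$. Let $\Phi$ be the linear map that scales $V^{H_1}$ by $\epsilon^c$ and its orthogonal complement by $\epsilon^{c-1}$.
Among the primitive sublattices of $\Delta\cap V^{H_1}$, including $0$, let $\Delta_0$ minimize $\epsilon^{c\rk(\Delta_0)/2}\cov(\Delta_0)$. Let $V_0$ be its span.
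Comparison with $0$ gives $\cov(\Delta_0)\le\epsilon^{-1/4}$.
We apply Theorem~\ref{thm:KM} to $\Delta/\Delta_0\subset V/V_0$ and $\psi(s)=\Phi a^nu(s)$.
As before, it suffices to consider invariant primitive sublattices $\Delta'\supsetneq\Delta_0$.

If $\Delta'\subset V^{H_1}$, the choice of $\Delta_0$ gives
\[
\cov\bigl(\Phi(\Delta'/\Delta_0)\bigr)\ge\epsilon^{c\rk(\Delta'/\Delta_0)/2}.
\]
If not, then $S$ acts non-trivially on the span of $\Delta'$, because $S$ normally generates $H_1$.
This span therefore contains a unit vector in the sum of the non-trivial $S$-submodules, and such a vector is at distance $\gg1$ from $V^{H_1}$.
All singular values of $\epsilon^{-c}\Phi$ are at least $1$, so
\[
\cov\bigl(\Phi(\Delta'/\Delta_0)\bigr)\gg\epsilon^{1/2}\,\epsilon^{-1}\,\rho\,\epsilon^{1/4},
\]
which exceeds $1$ for small $\epsilon$.
Thus Theorem~\ref{thm:KM} applies with $\epsilon^{c/2}$ in the role of $\rho$.
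A vector violating (ii) yields a non-zero vector of length at most $(r+1)\epsilon^c$ in $\psi(s)(\Delta/\Delta_0)$. This has probability $O\bigl(((r+1)\epsilon^{c/2})^\alpha\bigr)$.
\end{proof}

\subsection{The Singular Set}\label{subsec:singular}
Let $\Lambda'$ be a subgroup of $G$ with centralizer $Z'$.
We call an orbit $\Lambda'y$ \emph{confined} if it is contained in $Z_0\{y_1,\dots,y_r\}$ for some compact set $Z_0\subset Z'$ and finitely many points $y_i$.

\begin{lemma}\label{lem:confined}
The closure $Y'$ of a confined orbit is $\Lambda'$-minimal and homogeneous. It is a finite union of compact orbits of a closed connected subgroup $C\subset Z'$.
\end{lemma}
\begin{proof}
Enlarging $Z_0$, we may assume that $y_i\in\Lambda'y$. The compact set $Y'$ contains a minimal set $Y''$, which contains a point $zy_i$ with $z\in Z_0$.
Then $z^{-1}Y''=\overline{\Lambda'y_i}=Y'$, so $Y'$ is minimal.
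Consequently, every $z\in Z'$ that maps one point of $Y'$ into $Y'$ lies in the stabilizer $C'$ of $Y'$ in $Z'$.
So $Y'$ is the union of the compact sets $(C'\cap Z_0)y_i$, and it consists of finitely many compact $C'$-orbits.
Let $C$ be the identity component of $C'$. The group $\Lambda'$ permutes the finitely many $C$-orbits in $Y'$ transitively, and preserves the sum of their $C$-invariant probability measures.
\end{proof}

The largest compact connected normal subgroup $K$ of $G$ commutes with $H$. So the $\Lambda$-orbit of a tame point is confined.

\begin{lemma}\label{lem:countable}
The tame points form countably many $Z$-orbits.
\end{lemma}
\begin{proof}
The set of tame points is clearly $Z$-invariant. Fix a finitely generated Zariski dense subgroup of $\Lambda$.
If $g\Gamma$ is tame, then some finite index subgroup of it preserves $Kg\Gamma$. For generators $\lambda_i$ of this subgroup, there are $\gamma_i\in\Gamma$ with $g\gamma_ig^{-1}\in K\lambda_i$.
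There are countably many possibilities for the tuple $(\lambda_i,\gamma_i)_i$.
If $g$ and $g'$ share a tuple, then $z=g'g^{-1}$ satisfies $z\lambda_iz^{-1}\in K\lambda_i$. By Zariski density, $zhz^{-1}\in Kh$ for all $h\in H$.
For unipotent $h$, uniqueness of the Jordan decomposition forces $zhz^{-1}=h$. Hence $z\in Z$.
\end{proof}

\begin{definition}
The \emph{singular set} $\cS$ consists of the points $y\in X$ that are not generic, or that are tame modulo some connected normal $\Q$-subgroup $L$ modulo which $x$ is not tame.
\end{definition}

By definition, $x\notin\cS$.
In the next statement, $(\phi_t)$ is a unipotent one-parameter subgroup of $H$, possibly trivial, and $t_k$ is uniformly distributed in $[0,k]$.
We let $\mu_k$ be a random element of $\Lambda$ that takes finitely many values and satisfies $\phi_{t_k}\in\Omega_1H_1\mu_k$.
Such elements exist. If $\phi$ is trivial, any finitely valued $\mu_k\in\Lambda_1$ is allowed.

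\begin{proposition}\label{prop:limit}
Let $y\in X\setminus\cS$. There are integers $N_k$ with the following property. Let $n_k\ge N_k$ be random times, with $n_k$, $s$ and $(t_k,\mu_k)$ independent, and put
\[
\lambda_k=h_{n_k}^{-1}g_{n_k}\mu_k\in\Lambda .
\]
Then the laws of $\lambda_ky$ are tight, and each of their limits gives measure zero to $\cS$.
\end{proposition}
\begin{proof}
Write $y=g\Gamma$. Fix countably many lattices $\Delta$ in representations $V$ of $H$ of dimension at most $d_0$; they will be specified below.
We claim that $N_k$ can be chosen so that the following holds.
\begin{itemize}
\item[$(\dagger)$] For each $\Delta$ and all $r,\eta>0$ there is $\epsilon>0$ such that, for large $k$, with probability at least $1-\eta$: the lattice $\lambda_k\Delta$ has no non-zero vector shorter than $\epsilon$, and every $p\in\Delta$ with $\norm{\lambda_kp}\le r$ and $\dist(\lambda_kp,V^H)\le\epsilon$ is $H$-fixed.
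\end{itemize}

First consider $\phi_{t_k}$ in place of $\lambda_k$. By Ratner's equidistribution theorem~\cite{Ra}, the law of $\phi_{t_k}\Delta$ converges to the invariant probability measure on a closed orbit $F\Delta$, where $F$ is connected.
The group $F$ fixes $\Delta\cap V^H$ pointwise. For each other $p\in\Delta$, the set $\{f\in F:fp\in V^H\}$ is analytic and does not contain $e$, so it is null.
As $\epsilon\to0$, the closed sets of lattices in $F\Delta$ that violate $(\dagger)$ therefore decrease to a null set. So $(\dagger)$ holds for $\phi_{t_k}$.

Now write $\mu_k\in H_1\omega^{-1}\phi_{t_k}$ with $\omega\in\Omega_1$. Then $m(\mu_k\Delta)=m(\omega^{-1}\phi_{t_k}\Delta)$, which is bounded below in probability.
Apply Proposition~\ref{prop:avoid} to the finitely many lattices $\mu_k\Delta$, choosing $N_k$ by a diagonal argument. This gives the first part of $(\dagger)$.
It also shows that, with high probability, any $p$ as in the second part is $H_1$-fixed. In that case $\lambda_kp=\omega^{-1}\phi_{t_k}p$, so $p$ is $H$-fixed with high probability by the previous paragraph. This proves $(\dagger)$.

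Taking $\Delta=g\Z^d$ gives tightness, by Mahler's criterion. Let $\nu$ be a limit law.

\emph{Non-generic points.} Take $\Delta=g\bigwedge\g_\Z$, where $\g_\Z$ is a $\Gamma$-invariant lattice in $\g_\Q$.
If $g'\Gamma$ is not generic, then $g'^{-1}Hg'$ lies in a proper connected $\Q$-subgroup $\mathbf D$. This subgroup is not normal, since $x$ is generic.
Let $p\in\bigwedge\g_\Z$ represent its Lie algebra. Then $g'p\in V^H$.
There are countably many such $p$. If $\nu$ charged the set $\{g'\Gamma:g'p\in V^H\}$, then $(\dagger)$ would show that $g\gamma p$ is $H$-fixed for some $\gamma\in\Gamma$.
Then $g^{-1}Hg$ would normalize $\gamma\mathbf D\gamma^{-1}$. As $y$ is generic, $\mathbf D$ would be normal, a contradiction.

\emph{Tame points.} Let $x$, and hence $y$, not be tame modulo $L$. We work in $G/L$ without changing notation.
By Lemma~\ref{lem:countable}, it suffices to show that $\nu(Z_0y_0)=0$ for countably many tame points $y_0$ and all compact sets $Z_0\subset Z$.
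Write $\Lambda y_0\subset\bigcup_iKy_i$ with finitely many $y_i=f_i\Gamma\in\Lambda y_0$. We use the lattices
\[
\Delta_i=\rho_L(g)\operatorname{Mat}(\Z)\rho_L(f_i)^{-1},
\]
on whose span $H$ acts by conjugation. Here the integer matrices are taken with respect to a $\Gamma$-invariant lattice.
For every value of $\lambda_k$ there is $i$ with $y_0\in K\lambda_ky_i$.
So if $\lambda_ky$ is close to $Z_0y_0$, then $\lambda_k(g\gamma f_i^{-1})\lambda_k^{-1}$ is close to $Z_0K\subset Z$ for some $\gamma\in\Gamma$.
If $\nu(Z_0y_0)>0$, then $(\dagger)$ shows that some $\rho_L(g\gamma f_i^{-1})$ commutes with $\rho_L(H)$.
The kernel of $\rho_L$ is finite and $H$ is connected, so $g\gamma f_i^{-1}\in Z$. Then $y\in Zy_i$ is tame, a contradiction.
\end{proof}

\begin{corollary}\label{cor:diverge}
Let $y\in X\setminus\cS$, and let $p\in\bigwedge\g$ not be fixed by $H$. Then there are $\lambda_k\in\Lambda$ such that $\lambda_ky$ converges to a point outside $\cS$ and $\norm{\lambda_kp}\to\infty$.
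\end{corollary}
\begin{proof}
If $p$ is not $H_1$-fixed, take $\phi$ trivial and $\mu_k=e$. Otherwise take $\phi$ such that the polynomial $\phi_tp$ is not constant; then $\lambda_kp\in\Omega_1^{-1}\phi_{t_k}p$.
In both cases $\norm{\lambda_kp}\to\infty$ in probability, provided $N_k\to\infty$.
Any point outside $\cS$ in the support of a limit law is then the limit of a sequence as required.
\end{proof}

\subsection{The Drift}\label{subsec:drift}
\begin{theorem}\label{thm:drift}
If $\Lambda_1x$ is not confined, then $Y$ contains the orbit of some point outside $\cS$ under a non-trivial unipotent one-parameter subgroup of $G$.
\end{theorem}
\begin{proof}
\emph{Step 1: A stationary limit.}
Exhaust $Z_1$ by compact sets $Z^{(k)}$. Since $\Lambda_1x$ is not confined, there are $k$ elements of $\Lambda_1$ such that $\mu'x\notin Z^{(k)}\mu x$ for any two distinct ones $\mu,\mu'$.
Let $\mu_k$ be uniformly distributed on them. Let $\theta_n$ be the image under $g_n$ of the law of $\mu_kx$.
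Let $n_k$ be uniformly distributed in $[N_k,2N_k]$, where $N_k\to\infty$ sufficiently fast.
Shift the process $(h_n,\theta_n,i_n,u_n)_n$ by $n_k$ and pass to a limit in law along a subsequence, viewing the $\theta_n$ as measures on the one-point compactification of $X$.
We obtain a stationary process $\omega=(h_n,\theta_n,i_n,u_n)_{n\in\Z}$.
Let $\cF_n$ be generated by the $h_l,\theta_l$ with $l\le n$ and the $i_l,u_l$ with $l<n$. The following properties pass to the limit.
\begin{itemize}
\item[(a)] The index $i_n$ is uniformly distributed and independent of $\cF_n$.
\item[(b)] We have $\theta_{n+1}=(au_n)_*\theta_n$ and $h_{n+1}Y=au_nh_nY$.
\item[(c)] For $\tau\ge1$, the element $u_{[\tau]}=a^{-\tau}(au_{-1})\cdots(au_{-\tau})$ lies in $U_{i_{-\tau}}(h_{-\tau})$.
\item[(d)] Almost surely $\theta_0(h_0(Y\setminus\cS))=1$. This is Proposition~\ref{prop:limit}.
\end{itemize}
We claim that, in addition:
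\begin{itemize}
\item[(e)] For every compact $Z_0\subset Z_1$ and $\eta>0$, there is an open neighbourhood $\mathcal O$ of $Z_0$ in $G$ with $\E\,(\theta_0\otimes\theta_0)\{(y,y'):y'\in\mathcal Oy\}\le\eta$.
\end{itemize}
For $\mu,\mu'\in\Lambda_1$, consider the lattice $\Delta=\mu'\operatorname{Mat}_d(\Z)\mu^{-1}$, with $H_1$ acting by conjugation.
Since $m(\mu\Z^d)=m(\Z^d)$, Proposition~\ref{prop:avoid}(i) provides an element $g_n$ that moves both $\mu\Z^d$ and $\mu'\Z^d$ into a compact set independent of $\mu,\mu'$.
So $m(\Delta)$ is bounded below uniformly, and Proposition~\ref{prop:avoid}(ii) applies to all these lattices with the same $\epsilon$.
If $g_n\mu'x\in\mathcal Og_n\mu x$, then $g_n(\mu'\gamma\mu^{-1})g_n^{-1}\in\mathcal O$ for some $\gamma\in\Gamma$.
Take $\mathcal O$ bounded and close to $Z_0$. Outside an event of probability $\eta$, it follows that $\mu'\gamma\mu^{-1}\in Z_1\cap\mathcal O$.
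For large $k$ this forces $\mu=\mu'$, which has probability $1/k$. The set in (e) is open, so the bound passes to the limit.

\emph{Step 2: Directions that do not diverge.}
Let $\mathfrak q$ be the Lie algebra of $U$-fixed vectors in $\pi_>\g$. It consists of nilpotent matrices. Put $Q=\exp\mathfrak q$.
The space $\g^U$ is $a$-invariant, so Lemma~\ref{lem:expansion}(ii) gives $\g^U=\g^{H_1}\oplus\mathfrak q$.
Let $\mathfrak b$ be the closed unit ball of $\g^U$.
Going back $\tau$ steps turns a displacement $\xi\in\mathfrak b$ between two points into $\Ad(a^{-\tau})\xi$. As $\tau\to\infty$, this converges uniformly to the $\g^{H_1}$-component of $\xi$.
By (b), (e) and stationarity, we conclude that almost surely
\begin{equation}\label{eq:nonatomic}
\theta_0(\exp(\mathfrak b)y)=0\quad\text{for $\theta_0$-almost every }y .
\end{equation}

\emph{Step 3: Resampling the past.}
For $(h,y)\in\Omega\times X$, define the closed set
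\[
f(h,y)=\{z\in Q:zy\in hY\}.
\]
The map $f$ is upper semicontinuous, hence Borel, with values in the compact metrizable space of closed subsets of $Q$. It satisfies
\begin{equation}\label{eq:f}
\begin{aligned}
f(h,zy)&=f(h,y)z^{-1}&&\text{for }z\in Q,\\
f(h',uy)&=f(h,y)&&\text{if }u\in U\text{ and }h'Y=uhY.
\end{aligned}
\end{equation}
Enlarge the probability space by a point $y$ with conditional law $\theta_0$ given $\omega$.
By Lusin's theorem, $f$ is continuous on a compact set $E$ with $\Pro[(h_0,y)\notin E]<1/(6q)$.

Put $y_{-\tau}=u_{[\tau]}^{-1}a^{-\tau}y$. Given $\omega$, this point has law $\theta_{-\tau}$. So it is conditionally independent of $\omega$ given $\cF_{-\tau}$.
The $\sigma$-algebras generated by $\cF_{-\tau}$ and $y_{-\tau}$ decrease with $\tau$.
The conditional probability of $(h_0,y)\notin E$ with respect to them is
\[
\Psi_\tau(\omega,y)=\Pro'\bigl[(h_0',\,a^\tau u'_{[\tau]}u_{[\tau]}^{-1}a^{-\tau}y)\notin E\bigr],
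\]
where $\omega'$ is drawn from the conditional law $\Pro'$ of $\omega$ given $\cF_{-\tau}$.
By Doob's maximal inequality, the set
\[
E'=\{(\omega,y):(h_0,y)\in E\text{ and }\Psi_\tau(\omega,y)\le1/(3q)\text{ for all }\tau\}
\]
has positive measure. Fix a typical $(\omega,y)\in E'$.
By \eqref{eq:nonatomic}, there are $\xi_k\to0$ in $\g\setminus\g^U$ with $(\omega,\exp(\xi_k)y)\in E'$.

Fix $\epsilon>0$, and consider the polynomial maps $P_{k,\tau}(u)=\Ad(a^\tau ua^{-\tau})\xi_k$.
We have $\norm{P_{k,\tau+1}}\ll\norm{P_{k,\tau}}$. Since $\xi_k\notin\g^U$, we also have $\norm{P_{k,\tau}}\to\infty$ as $\tau\to\infty$.
Let $\tau=\tau_k$ be the first time at which $\norm{P_{k,\tau}}\ge\epsilon$, and write $P_k=P_{k,\tau_k}$. Then $\tau_k\to\infty$ and $\norm{P_k}\asymp\epsilon$ for large $k$.
By (a), (c) and Theorem~\ref{thm:steer}(ii), with $\Pro'$-probability at least $1/q$ the bounded element $\tilde u_k=u'_{[\tau]}u_{[\tau]}^{-1}$ satisfies $\norm{P_k(\tilde u_k)}\asymp\epsilon$.
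Since $1/q>2/(3q)$, we can choose $\omega'$ such that this holds and, with $\hat u_k=a^\tau\tilde u_ka^{-\tau}$, both
\[
(h_0',\hat u_ky)\quad\text{and}\quad(h_0',\hat u_k\exp(\xi_k)y)
\]
lie in $E$. By (b), we have $h_0'Y=\hat u_kh_0Y$.
Along a subsequence, the two points converge to $(h^*,y^*)$ and $(h^*,\exp(\xi)y^*)$, where $\xi=\lim P_k(\tilde u_k)$ has norm $\asymp\epsilon$.

\emph{Step 4: The direction of the drift.}
We show that $\xi\in\mathfrak q$. For $u\in U$ we have $\Ad(u)P_k(\tilde u_k)=P_k(a^{-\tau}ua^\tau\tilde u_k)$.
The polynomials $P_k$ are bounded and $a^{-\tau}ua^\tau\to e$, so $\xi$ is $U$-fixed.
Next write $\Ad(a^{-\tau})\xi_k=\xi_k'+\xi_k''$ with $\xi'_k\in\g^{H_1}$ and $\norm{\xi''_k}$ minimal.
By \eqref{eq:expansion}, we have $\norm{\xi_k''}\ll\mathrm e^{-c\tau}$. Therefore $(1-\pi_>)P_k=\xi_k'+o(1)$ uniformly on compact sets.
Evaluating at $e$ gives $\xi'_k\to0$. Hence $(1-\pi_>)\xi=0$, as required.

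By \eqref{eq:f} and the continuity of $f$ on $E$,
\[
f(h_0,y)=f(h^*,y^*)\quad\text{and}\quad f(h_0,y)=f(h^*,\exp(\xi)y^*)=f(h^*,y^*)\exp(-\xi).
\]
So $f(h_0,y)$ is invariant under right translation by $\exp(\xi)$.
As $\epsilon$ was arbitrary, the stabilizer of $f(h_0,y)$ is a non-discrete closed subgroup of $Q$. It therefore contains a non-trivial one-parameter subgroup $Q'$.
By (d) we have $e\in f(h_0,y)$, so $Q'y\subset h_0Y$. Also by (d), the point $h_0^{-1}y$ lies outside $\cS$. Its orbit under $h_0^{-1}Q'h_0$ is the one we want.
\end{proof}

\section{Orbit Closures}\label{sec:closures}
We prove Theorem~\ref{thm:structure} by induction on $\dim G$, the case $\dim G=0$ being trivial. There are two cases, according to whether or not the following holds.
\begin{itemize}
\item[(U)] $Y$ contains the orbit of some point outside $\cS$ under a non-trivial unipotent one-parameter subgroup of $G$.
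\end{itemize}
They are treated in \S\ref{subsec:U} and \S\ref{subsec:noU}. The results of the introduction are deduced in \S\ref{subsec:end}.

\subsection{Unipotent Orbits}\label{subsec:U}
Call a subset of $X$ a \emph{Ratner orbit} if it is the support of an ergodic invariant probability measure for a unipotent one-parameter subgroup.
The closure of every unipotent orbit is a Ratner orbit~\cite{Ra}.
A Ratner orbit through $g\Gamma$ has the form $g\bL(\R)^\circ\Gamma$ for a connected $\Q$-subgroup $\bL$ \cite[Proposition~3.2]{Sh91}.
Let $p_{\bL}\in\bigwedge\g_\Z$ be a primitive vector representing the Lie algebra of $\bL$. Since $\bL$ is unimodular, the vector $gp_{\bL}$ depends only on the orbit, up to sign.

We use the following consequence of \cite[Theorem~1.1 and its corollaries]{MS}.

\begin{theorem}[Mozes--Shah]\label{thm:MS}
Let $Y_k$ be Ratner orbits containing points $y_k\to y'$. Along a subsequence, there are a Ratner orbit $Y'\ni y'$ and elements $c_k\to e$ of $G$ such that $Y_k\subset c_kY'$ and every point of $Y'$ is a limit of points of the $Y_k$.
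\end{theorem}

\begin{proposition}\label{prop:U}
Assume \textup{(U)}, and that Theorem~\textup{\ref{thm:structure}} holds in smaller dimensions. Then its conclusion holds for $x$.
\end{proposition}
\begin{proof}
Among the Ratner orbits that are contained in $Y$ and meet $X\setminus\cS$, choose one of maximal dimension. Write it as $Y_0=g\bL(\R)^\circ\Gamma$ with $y=g\Gamma\notin\cS$. By (U), we have $\dim\bL>0$.

Suppose that $p=gp_{\bL}$ is not $H$-fixed. Let $\lambda_k$ be as in Corollary~\ref{cor:diverge}, and apply Theorem~\ref{thm:MS} to $Y_k=\lambda_kY_0$.
The resulting orbit $Y'$ is contained in $Y$ and meets $X\setminus\cS$. By maximality, $\lambda_kY_0=c_kY'$.
Then $\lambda_kp=\pm c_kp'$, where $p'$ is the vector of $Y'$. This contradicts $\norm{\lambda_kp}\to\infty$.

So $g^{-1}Hg$ normalizes $\bL$. As $y$ is generic, $\bL$ is normal in $\bG$, and $Y_0=Ly$.
Apply the induction hypothesis to the image of $y$ in $X/L$. We get a connected normal $\Q$-subgroup $\bL'\supset\bL$ such that $\overline{\Lambda Ly}$ is $L'$-invariant and $y$ is tame modulo $L'$.
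Since $y\notin\cS$, the point $x$ is also tame modulo $L'$. By Lemma~\ref{lem:confined}, its orbit closure $\bar Y$ in $X/L'$ is minimal.
The set $\overline{\Lambda Ly}\subset Y$ is the full preimage of a non-empty closed invariant subset of $\bar Y$, hence of $\bar Y$ itself. It therefore equals $Y$, and $Y$ is $L'$-invariant.
\end{proof}

\subsection{The Remaining Case}\label{subsec:noU}
\begin{proposition}\label{prop:noU}
If \textup{(U)} fails, then $x$ is tame.
\end{proposition}
\begin{proof}
We first note the following.
\begin{itemize}
\item[$(*)$] If $0\ne\xi\in\g$ and $\exp(\R\xi)x\subset Y$, then $\xi$ is $H$-fixed and not nilpotent.
\end{itemize}
Indeed, $\xi$ is not nilpotent because $x\notin\cS$. If it were not $H$-fixed, take $\lambda_k$ from Corollary~\ref{cor:diverge}, with $\lambda_kx\to y'\notin\cS$.
Any limit $\xi'$ of $\Ad(\lambda_k)\xi/\norm{\Ad(\lambda_k)\xi}$ is non-zero and nilpotent, and $\exp(\R\xi')y'\subset Y$. This would give (U).

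By Theorem~\ref{thm:drift}, the orbit $\Lambda_1x$ is confined. By Lemma~\ref{lem:confined}, its closure consists of finitely many, say $r$, compact orbits of a closed connected group $C\subset Z_1$.
By $(*)$, the group $H$ centralizes $C$. Fix a compact set $C_0$ with $C=C_0(C\cap\Gamma)$.
Let $\bG_1$ be the smallest $\Q$-subgroup containing $H_1$. It is connected and perfect. So $G_1x$ is closed, and therefore $C\subset G_1$.

\emph{Step 1: $\bG_1$ is normal.}
The $r!$-th powers of the elements of $\Lambda_1$ generate a subgroup $\Lambda'$ that is normal in $\Lambda$, Zariski dense in $H_1$, and preserves $Cx$.
Hence $\Lambda'\lambda x\subset C_0\lambda x$ for every $\lambda\in\Lambda$.
Fix $\mu_1,\dots,\mu_l\in\Lambda'$ generating a Zariski dense subgroup $\Lambda''$ of $H_1$.
For $\lambda\in\Lambda$, choose $c_i(\lambda)\in C_0^{-1}$ with $c_i(\lambda)\mu_i\in\lambda\Gamma\lambda^{-1}$.
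Let $\Gamma_\lambda$ be the group generated by these elements and by a fixed finite generating set of $C\cap\Gamma$. Then
\[
\Gamma_\lambda\subset\lambda\Gamma\lambda^{-1}\cap CH_1\quad\text{and}\quad\Lambda''\subset C_0\Gamma_\lambda .
\]
The Zariski closure $\mathbf D$ of $\lambda^{-1}\Gamma_\lambda\lambda$ is defined over $\Q$. By Chevalley's theorem it is the stabilizer of a rational line $\R p$ in some $\Q$-representation, and $\mathbf D\cap\Gamma$ acts on $p$ by signs.
So $\Lambda''\lambda p\subset\pm C_0\lambda p$ is bounded. It follows that $H_1$ fixes $\lambda p$, and hence $p$. Therefore $\bG_1\subset\mathbf D$.

For $\lambda=e$, this shows that $\bG_1$ is the Zariski closure of $CH_1$. So $H$ normalizes $\bG_1$, and $\bG_1$ is normal in $\bG$ because $x$ is generic.
It then follows that $\Gamma_\lambda$ is Zariski dense in $\bG_1$ for every $\lambda$.

\emph{Step 2: $Z_1\Gamma$ is a closed subgroup.}
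Since $\g_1$ is perfect, Step 1 gives $\g_1=\h_1+[\mathfrak c,\mathfrak c]$.
By $(*)$, the algebra $[\mathfrak c,\mathfrak c]$ contains no non-zero nilpotent element, so it is compact semisimple.
Thus $\h_1$ is the span of the nilpotent elements of $\g_1$, and $[\mathfrak c,\mathfrak c]$ is its largest compact semisimple ideal. Both are normalized by $G$.
In particular, $Z_1$ is normal in $G$.
Let $Z_2$ be the centralizer of $\bG_1$ in $G$. It is the group of real points of a normal $\Q$-subgroup, so $Z_2\Gamma$ is closed.
The quotient $Z_1/Z_2$ embeds in $\operatorname{Aut}([\mathfrak c,\mathfrak c])$ as a closed subgroup, so it is compact.
Hence $E=Z_1\Gamma$ is a closed subgroup of $G$, and $\Gamma$ is a lattice in $E$.

\emph{Step 3: $\Lambda\cap E$ has finite index in $\Lambda$.}
Let $\mathcal A$ be the real matrix algebra spanned by $G_1$, and put $\mathcal A_\Z=\mathcal A\cap\operatorname{Mat}_d(\Z)$.
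For $\lambda\in\Lambda$, the lattice $\lambda\mathcal A_\Z\lambda^{-1}$ in $\mathcal A$ has constant covolume and contains $\Gamma_\lambda$.
The products of at most $d^2$ generators of $\Gamma_\lambda$ span $\mathcal A$, and they are bounded independently of $\lambda$.
By Mahler's criterion, these lattices form a relatively compact family.
The conjugation action of $G$ on $\mathcal A$ has kernel $Z_2$. So we can write
\[
\lambda\in b_\lambda Z_2\Gamma\qquad(\lambda\in\Lambda)
\]
with $b_\lambda$ in a compact subset of $G$.
The elements $b_\lambda^{-1}c_i(\lambda)\mu_ib_\lambda$ lie in $\Gamma$ and are bounded, so they take finitely many values.
Suppose that $\lambda$ and $\lambda'$ give the same values for all $i$. Then $b=b_{\lambda'}b_\lambda^{-1}$ conjugates $c_i(\lambda)\mu_i$ to $c_i(\lambda')\mu_i$.
So the automorphism of $H_1$ induced by $b$ commutes with conjugation by each $\mu_i$, and hence with all inner automorphisms.
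Since $H_1$ is perfect, this automorphism is trivial. Thus $b\in Z_1$ and $\lambda E=\lambda'E$.

\emph{Step 4: Conclusion.}
The group $H$ acts on the Lie algebra of $E$, which is that of $Z_1$, through the unipotent group $H/H_1$.
So Theorem~\ref{thm:RS} applies to $\Lambda^*=\Lambda\cap E$. We get $\overline{\Lambda^*x}=Fx$ for a closed group $F\supset\Lambda^*$ in which $F\cap\Gamma$ is a lattice.

We now use the argument of Borel's density theorem. The Zariski closure of $F\cap\Gamma$ is the stabilizer of a line in some representation.
The $F$-orbit of this line carries an $F$-invariant probability measure. The stabilizer of this measure is algebraic~\cite[\S3.2]{Zi}, so it contains $H$.
A probability measure on projective space that is invariant under a unipotent flow is supported on its fixed points. Hence $H$ fixes the line.
As $x$ is generic, $F\cap\Gamma$ is Zariski dense in $\bG$.

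It follows that $F^\circ$ is normal in $G$. By $(*)$, it contains no non-trivial unipotent one-parameter subgroup. The radical of $G$ is unipotent, so $F^\circ$ is compact.
Since $Fx$ has finite volume, it consists of finitely many $F^\circ$-orbits. By Step 3, $x$ is tame.
\end{proof}

\subsection{Proofs of the Main Results}\label{subsec:end}
\begin{proof}[Proof of Theorem~\textup{\ref{thm:structure}}]
After conjugating $H$ and $\Lambda$, we may assume that $x=e\Gamma$. We may also pass to a finite index subgroup of $\Gamma$ that lies in $\SL_d(\Z)$, since both conclusions descend under finite covers.
If (U) holds, apply Proposition~\ref{prop:U}. If not, Proposition~\ref{prop:noU} gives the conclusion with $\bL$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Again assume that $x=e\Gamma$. The smallest $\Q$-subgroup containing $H$ is connected and has no non-trivial characters, so its radical is unipotent.
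It is therefore the image of a standard group $\tilde\bG$ under a $\Q$-isogeny.
Let $\tilde H$ be the identity component of the preimage of $H$ in $\tilde G$, and let $\tilde\Lambda\subset\tilde H$ be the preimage of $\Lambda$. Choose an arithmetic subgroup $\tilde\Gamma$ that maps into $\Gamma$.
The point $e\tilde\Gamma$ is generic, and the map $\tilde G/\tilde\Gamma\to X$ is proper and sends homogeneous sets to homogeneous sets.
So we may assume that we are in the setting of Theorem~\ref{thm:structure}.
Then $\overline{\Lambda x}$ is the full preimage of the orbit closure of a tame point of $X/L$. That closure is homogeneous by Lemma~\ref{lem:confined}.
The fibres of $X\to X/L$ are $L$-orbits of finite volume, so the preimage is homogeneous as well.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:dense}}]
The point $x=e\SL_d(\Z)$ is generic, and the group $\bL$ in Theorem~\ref{thm:structure} is either $\SL_d$ or trivial.
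In the second case $\Lambda x$ is finite. Then $\Lambda\cap\SL_d(\Z)$ is Zariski dense in $H$, so the Zariski closure of $H$ is a proper $\Q$-subgroup, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:torus}}]
The torus is a $\Lambda$-invariant fibre of the arithmetic quotient of $\SL_d(\R)\ltimes\R^d$.
By Theorem~\ref{thm:main}, an orbit closure in it is a compact orbit of a closed group $F$.
The identity component $F^\circ$ preserves the fibre, so it consists of translations.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.
\bibitem{BS} T.~B\'enard and N.~de Saxc\'e, \emph{Random walks with bounded first moment on finite-volume spaces}, Geom. Funct. Anal. 32 (2022).
\bibitem{Ben} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).
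\bibitem{Ben2} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires (II)}, Adv. Stud. Pure Math. 26 (2000).
\bibitem{BQ1} Y.~Benoist and J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem{BQ3} Y.~Benoist and J.-F.~Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (III)}, Ann. of Math. 178 (2013).
\bibitem{Bor} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem{Bre} E.~Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. 8 (2014).
\bibitem{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).
\bibitem{EL} A.~Eskin and E.~Lindenstrauss, \emph{Random walks on locally homogeneous spaces}, preprint.
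\bibitem{Gui} Y.~Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).
\bibitem{GR} Y.~Guivarc'h and A.~Raugi, \emph{Actions of large semigroups and random walks on isometric extensions of boundaries}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{GS} Y.~Guivarc'h and A.~N.~Starkov, \emph{Orbits of linear group actions, random walks on homogeneous spaces and toral automorphisms}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem{Kl} D.~Kleinbock, \emph{An extension of quantitative nondivergence and applications to Diophantine exponents}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{KM} D.~Kleinbock and G.~A.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).
\bibitem{Kr} A.~J.~Krener, \emph{A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems}, SIAM J. Control 12 (1974).
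\bibitem{LO} M.~Lee and H.~Oh, \emph{Topological proof of Benoist--Quint's orbit closure theorem for $\mathrm{SO}(d,1)$}, J. Mod. Dyn. 15 (2019).
\bibitem{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem{MY} C.~G.~Moreira and J.-C.~Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).
\bibitem{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem{Mu} R.~Muchnik, \emph{Semigroup actions on $\mathbb T^n$}, Geom. Dedicata 110 (2005).
\bibitem{PS} R.~Prohaska and C.~Sert, \emph{Markov random walks on homogeneous spaces and Diophantine approximation on fractals}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{PSS} R.~Prohaska, C.~Sert and R.~Shi, \emph{Expanding measures: random walks and rigidity on homogeneous spaces}, Forum Math. Sigma 11 (2023).
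\bibitem{Ra} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem{Sh91} N.~Shah, \emph{Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. 289 (1991).
\bibitem{Sh98} N.~Shah, \emph{Invariant measures and orbit closures on homogeneous spaces for actions of subgroups generated by unipotent elements}, in: Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res. Stud. Math. 14 (1998).
\bibitem{SW} D.~Simmons and B.~Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).
\bibitem{Zi} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
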